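# Subconvexity for Dirichlet twists of GL(n) L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let π be a cuspidal automorphic representation of GL(n) over ℚ. We prove a subconvex bound for L(1/2, π⊗χ) in the conductor of χ, for every n and every Dirichlet character χ. The conductor may be prime, and it may share factors with the level of π. We also prove a level-aspect bound that covers depth zero supercuspidal ramification.

## 1. Introduction

Let π be a unitary cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A)$, where $\mathbb A=\mathbb A_{\mathbb Q}$, and let χ be a primitive character modulo $q$. Voronoi summation converts a sum of $\lambda_\pi(m)\chi(m)$ of length $Y$ into a dual sum of length about $q^n/Y$. Corbett [Co] established the formula when the level and the modulus ramify jointly.

This transformation gains nothing at $Y=q^{n/2}$. Finding cancellation at that length is the subconvexity problem, which asks for a power saving over
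$$L(\tfrac12,\pi\otimes\chi)\ll q^{n/4+\varepsilon}.$$

**Previous results.**

- For $n=1$ the problem was solved by Burgess [Bu], and for $n=2$ by Duke, Friedlander and Iwaniec [DFI].
- For $n=3$ and prime $q$ it was solved by Munshi [Mu], after work of Blomer [Bl]. See also [HoN, Ber]. Certain Rankin–Selberg products of degrees 4 and 6 are treated in [Gh, Sh].
- For general $n$, Soundararajan and Thorner [ST] saved a small power of $\log q$. Nelson [N2] proved subconvexity in the $t$-aspect, and Yang [Y] improved the exponent.
- Hu and Nelson [HN2] proved subconvexity for all $n$, jointly in $q$ and $t$, when $q$ is a **perfect square** coprime to the level of π.

Hu and Nelson single out $n\ge4$ with $q$ prime as the remaining essential case [HN1, §1.2]. Their microlocal test vectors are not available there. (A bound for general $n$ was announced in the earlier preprint [VO]. The later papers just cited treat the problem as open, and we do not use that preprint.)

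**New results.** Put
$$\delta_n=\frac1{4(n+1)(4n+9)}.$$

**Theorem 1.** *Let $n\geq2$ and let π be a unitary cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A)$. There is $A=A(\pi)$ such that, for every $q$, every primitive χ modulo $q$ and every real $t$,*
$$L(\tfrac12+it,\pi\otimes\chi)\ll_{\pi,\varepsilon}(1+|t|)^Aq^{n/4-\delta_n+\varepsilon}.$$
*For squarefree $q$, one may replace $\delta_n$ by $2\delta_n$.*

No form of the Ramanujan conjecture is assumed. Mellin inversion gives, for fixed $w\in C_c^\infty(0,\infty)$,
$$\sum_m\lambda_\pi(m)\chi(m)w(m/Y)\ll Y^{1/2}q^{n/4-\delta_n+\varepsilon}.$$
This saves a power once $Y\ge q^{n/2-2\delta_n+\eta}$ with $\eta>0$, which goes below the Voronoi threshold.

Theorem 1 follows from a level-aspect theorem in which the representation need not be a twist.

**Theorem 2.** *Fix $n\ge2$, an integer $q_0\geq 1$ and a representation $\sigma_\infty$ of $\mathrm{GL}_n(\mathbb R)$. Let σ be a unitary cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A)$ with archimedean component $\sigma_\infty$, and let $(q,q_0)=1$. Suppose that σ has a nonzero vector fixed by the principal congruence subgroup of level $q_0q$, and that $q^n$ divides the conductor of σ. Then*
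$$L(\tfrac12+it,\sigma)\ll_{n,q_0,\sigma_\infty,\varepsilon}(1+|t|)^Aq^{n/4-\delta_n+\varepsilon},$$
*with $A=A(n,\sigma_\infty)$. For squarefree $q$, one may replace $\delta_n$ by $2\delta_n$.*

The conductor of such a σ is $\asymp q^n$, so the bound is subconvex. For example, σ may be any depth zero supercuspidal at a large prime $q$, and unramified at the other primes.

The dependence on $t$ is only polynomial. For $n\le3$ the exponent in Theorem 1 does not compete with the known ones.

**Method and credit.** We use amplification [DFI] for a $\mathrm{GL}_{n+1}\times\mathrm{GL}_n$ period, following Nelson [N1, N2]. From those papers we also take three ideas: using the centre of $\mathrm{GL}_n$, supporting a test function near the identity, and using duality in the cusp. As in [Y], the cusp form lives on the smaller group and an Eisenstein series on the larger one. Our test vectors are variants of Howe's vectors.

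The main new ingredient is Proposition 5, an operator norm estimate for $\mathrm{GL}_{n+1}(\mathbb Z/p^k)$ that holds for every $k\ge1$. It replaces the volume bound of [N1, HN1]. The local functional equation, which is also the source of Corbett's ramified Bessel transforms, shows that our vectors have spread-out Fourier expansions along two opposite unipotent groups. A $TT^*$ argument turns this into a power saving.

## 2. Conventions and standard inputs

**Theorem 2 implies Theorem 1.** Write $a(\cdot)$ for conductor exponents. By [JS2] we may choose $k_0$ so that the following holds at each prime where π ramifies: $\pi_p$ has a fixed vector of principal level $p^{k_0}$, and $a(\pi_p\otimes\chi_p)=n\,a(\chi_p)$ whenever $a(\chi_p)\ge k_0$.

Let $q_0$ be the product of $p^{k_0}$ over those ramified primes with $a(\chi_p)<k_0$, and remove these primes from $q$. Then Theorem 2 applies to $\sigma=\pi\otimes\chi$, and only finitely many pairs $(q_0,\sigma_\infty)$ occur.

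**Notation.** From now on σ is as in Theorem 2, and we may assume that $q$ is large. Put
$$Q=q_0q,\qquad D=Q^{n(n+1)/2},\qquad \mathcal T=2+|t|.$$
We write $F_1\preccurlyeq F_2$ if $|F_1|\ll q^\varepsilon\mathcal T^AF_2$ for every $\varepsilon>0$, with dependencies as in Theorem 2. This absorbs a bounded factor for each prime dividing $Q$.

Let $G=\mathrm{GL}_{n+1}$, and embed $H=\mathrm{GL}_n$ in the upper left corner. Write $[H]=H(\mathbb Q)\backslash H(\mathbb A)$, and likewise $[G]$. Let $N_m\subset\mathrm{GL}_m$ be the upper unipotent group, let $w_m$ be the antidiagonal permutation matrix, and put $g^\iota={}^tg^{-1}$. For a column $x$ and a row $y$ of length $n$, set
$$n^+(x)=\begin{pmatrix}1_n&x\\0&1\end{pmatrix},\qquad n^-(y)=\begin{pmatrix}1_n&0\\y&1\end{pmatrix},\qquad d(z)=\begin{pmatrix}1_n&0\\0&z\end{pmatrix}.$$
The groups $\mathrm{GL}_m(\mathbb Z_p)$ and $N_m(\mathbb Z_p)$ have volume one.

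Let $\psi_0$ be the standard character of $\mathbb A/\mathbb Q$, and put $\psi(x)=\psi_0(x/Q)$. It defines a character of $N_m$ through the sum of the superdiagonal entries. If $p^k\Vert Q$, then $\psi_p$ is trivial on $p^k\mathbb Z_p$ but not on $p^{k-1}\mathbb Z_p$.

We use standard Rankin–Selberg theory [JPSS, JS1, J1] and the following facts.

**(F1)** There is $\theta=\theta(n)<1/2$ such that every local factor $L(s,\sigma_v)$ is holomorphic for $\Re s>\theta$ [MS].

**(F2)** If $p^k\Vert Q$, then $a(\sigma_p)\le nk$. If $p\mid q$, then $L(s,\sigma_p)=L(s,\tilde\sigma_p)=1$, and $\gamma(s,\sigma_p,\psi_p)$ is a nonzero constant.

To see this, apply the Godement–Jacquet functional equation [GJ] to the indicator function of $1+p^kM_n(\mathbb Z_p)$ and a diagonal matrix coefficient of a fixed vector. The zeta integral is a nonzero constant, and the Fourier transform is supported in $M_n(\mathbb Z_p)$. Hence $\gamma(s,\sigma_p,\psi_p)$ is a power series in $p^s$. Its order at $p^s=0$ is $nk-a(\sigma_p)-\deg L(s,\sigma_p)^{-1}$, so this number is nonnegative. The same holds for $\tilde\sigma_p$, and the claims follow.

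**(F3)** For fixed $\eta>0$ we have $L(1+\eta,\sigma\times\tilde\sigma)\ll q^\varepsilon$ [Li]. Consequently the Hecke eigenvalues of σ at primes $\ell\nmid Q$ satisfy $\sum_{\ell\le X}|\lambda(\ell)|^2\ll X^{1+\varepsilon}q^\varepsilon$. We also have the convexity bound
$$L(s,\sigma)\ll\big(q(1+|s|)\big)^{n(1-\Re s)/2+\varepsilon}\qquad(0\le\Re s\le1).$$

Let $L^Q$ denote the $L$-function without its factors at $p\mid Q$. It satisfies the same convexity bound. By (F1) and (F2), it suffices to prove Theorem 2 for $L^Q$.

## 3. Whittaker vectors modulo $p^k$

In §§3–4 we fix $r=p^k\Vert Q$ and write ψ for $\psi_p$. Implied constants depend only on the rank. Let $K_m=\mathrm{GL}_m(\mathbb Z_p)$, let $K_m(r)$ be its principal congruence subgroup of level $r$, and put
$$J_m=N_m(\mathbb Z_p)K_m(r),\qquad\text{so that}\qquad [K_m:J_m]\asymp r^{m(m+1)/2}.$$
The character ψ extends to $J_m$, trivially on $K_m(r)$.

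**Lemma 3.** *Let ρ be an irreducible generic unitary representation of $\mathrm{GL}_m(\mathbb Q_p)$, with $m\geq2$ and $\rho^{K_m(r)}\ne0$. Let $v\mapsto W_v$ be its ψ-Whittaker model.*

*(a) If $v\in\rho^{K_m(r)}$ and $W_v(a\kappa)\neq0$, where $a=\mathrm{diag}(a_i)$ and $\kappa\in K_m$, then $|a_1|\le\dots\le|a_m|$.*

*(b) The $(J_m,\psi)$-eigenspace is spanned by one unit vector $v_0$. The model can be normalised so that $W_v(1)=\langle v,v_0\rangle$ for all $v\in\rho^{K_m(r)}$.*

*(c) The restriction of $W_{v_0}$ to $\mathrm{GL}_{m-1}(\mathbb Q_p)$ is supported on $N_{m-1}(\mathbb Q_p)J_{m-1}$. The vectors $\kappa v_0$, for κ in a set of representatives of $K_{m-1}/J_{m-1}$, are orthonormal.*

*(d) The $K_m$-span $V$ of $v_0$ is irreducible, and $\dim V\ll r^{m(m-1)/2}$.*

*Proof.* (a) The vector $\kappa v$ is fixed by $1+zE_{i,i+1}$ for $z\in r\mathbb Z_p$. Hence $\psi(za_i/a_{i+1})=1$ for all such $z$.

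(b), (c) By the Iwasawa decomposition there are $v\in\rho^{K_m(r)}$ and a diagonal $a$ with $W_v(a)\ne0$. By (a), the vector $av$ is fixed by the group $B^-(r)$ of lower triangular matrices in $K_m(r)$. Since $J_m=N_m(\mathbb Z_p)B^-(r)$, the projection of $av$ to the $(J_m,\psi)$-eigenspace has Whittaker value $W_v(a)$ at the identity. So this eigenspace is nonzero.

Let $W$ be the Whittaker function of any eigenvector, and suppose $W(h)\ne0$ with $h\in\mathrm{GL}_{m-1}$. Compare the left and right actions of the integral unipotent matrices supported in the last column. This shows that the last row of $h$ is congruent to $(0,\dots,0,1)$ modulo $r$. After multiplying by $K_{m-1}(r)$ on the right and by $N_{m-1}$ on the left, we may assume $h\in\mathrm{GL}_{m-2}$. Induction proves the support assertion.

Restriction of the Whittaker model to $\mathrm{GL}_{m-1}$ is injective, by the theory of the Kirillov model. So $W$ is determined by $W(1)$, and the eigenspace is a line. On $\rho^{K_m(r)}$, the functional $v\mapsto W_v(1)$ is $(J_m,\psi)$-equivariant, hence is a nonzero multiple of $\langle\cdot,v_0\rangle$. Orthonormality now follows from the support assertion.

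(d) Every irreducible summand of $V$ contains a nonzero projection of $v_0$, so $V$ is irreducible by (b). For $k=1$, the bound holds for all irreducible representations of $\mathrm{GL}_m(\mathbb F_p)$, by Green's degree formula [Gr].

Let $k\ge2$ and $j=\lfloor k/2\rfloor$. Under the abelian group $K_m(p^{k-j})/K_m(r)$ we have $V=\bigoplus V_\xi$. Here $1+Y$ acts on $V_\xi$ by $\psi(\operatorname{tr}\xi Y)$, and ξ runs over one conjugacy class in $M_m(\mathbb Z/p^j)$.

Choose ξ so that $v_0$ has a nonzero component in $V_\xi$. Then ξ has ones on the subdiagonal and zeros below it, so $e_1$ is a cyclic vector. Its centraliser is $(\mathbb Z/p^j)[\xi]^\times$, and its class therefore has size $\ll p^{jm(m-1)}$.

A matrix that commutes with ξ is determined by its value on $e_1$. So the stabiliser of ξ in $N_m(\mathbb Z_p)$ is $N'=N_m(\mathbb Z_p)\cap K_m(p^j)$. By Frobenius reciprocity and (b), ψ occurs at most once in $V_\xi|_{N'}$. If $k$ is even, $N'$ acts on $V_\xi$ by ψ, so $\dim V_\xi=1$.

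If $k$ is odd, $V_\xi|_{N'}$ is a sum of twists of ψ by characters of $N'/(N'\cap K_m(p^{j+1}))$. This quotient is the space $\mathfrak n(\mathbb F_p)$ of strictly upper triangular matrices. An element $1+p^jY'$ preserves $V_\xi$ and shifts these characters by
$$Y\mapsto\psi\big(\pm p^{2j}\operatorname{tr}([\xi,Y]Y')\big).$$
The map $Y\mapsto[\xi,Y]$ is injective on $\mathfrak n(\mathbb F_p)$, so every shift occurs. Thus each character has multiplicity at most one, and $\dim V_\xi\le p^{m(m-1)/2}$. The bound follows in both cases. ∎

## 4. The local estimate

Let Π be the representation of $G(\mathbb Q_p)$ unitarily induced from the trivial character of the Borel subgroup. It is irreducible and generic. Apply Lemma 3 to $(\Pi,\psi)$ to obtain $v_0$ and $V$. Apply it to $(\sigma_p,\bar\psi)$ to obtain $u_0$ and $U$. Define
$$v_u=\int_{K_n}\langle\kappa u_0,u\rangle\,\kappa v_0\,d\kappa\quad(u\in U),\qquad E=\{v_u:u\in U\}\subset V.$$
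We have $\kappa v_u=v_{\kappa u}$, so the subspace $E$ is $K_n$-stable. The centres of $K_n$ and $K_{n+1}$ act on $E$ by scalars. Hence $d(z)$, for $z\in\mathbb Z_p^\times$, acts on $E$ by a character $\omega(z)$.

Let $P$ be the orthogonal projection of $V$ onto $E$. We write $(x,r)$ for the largest divisor of $r$ dividing every entry of $x$.

**Lemma 4.** *Suppose $p\mid q$. For unit vectors $v\in E$ and $v'\in V$, any $x\in\mathbb Z_p^n$, and either sign,*
$$\int_{\mathbb Z_p}|\langle n^\pm(\zeta x)v,v'\rangle|^2\,d\zeta\ll\frac{(x,r)}r.$$

*Proof.* *The sign $+$.* Up to a constant factor, $v_u$ has coefficients $\langle\kappa u_0,u\rangle$ in the orthonormal system $\kappa v_0$, $\kappa\in K_n/J_n$. By Schur orthogonality and Lemma 3(d), their squared moduli sum to
$$[K_n:J_n]\,\|u\|^2/\dim U\gg r^n\|u\|^2.$$

The element $n^+(x)$ acts on $\kappa v_0$ by $\psi(\xi x)$, where ξ is the last row of $\kappa^{-1}$ modulo $r$. The classes with a given ξ are represented by $\kappa_0\kappa'$, with $\kappa_0$ fixed and $\kappa'\in K_{n-1}/J_{n-1}$. The vectors $\kappa_0\kappa'u_0$ are orthonormal by Lemma 3(c). By Bessel's inequality, these classes contribute at most $\|u\|^2$.

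Thus each $n^+$-eigencomponent of a unit vector $v\in E$ has squared norm $O(r^{-n})$. At most $r^{n-1}(x,r)$ rows ξ give a prescribed value η of $\xi x$ modulo $r$. So the component $v_\eta$ on which $n^+(\zeta x)$ acts by $\psi(\zeta\eta)$ satisfies $\|v_\eta\|^2\ll(x,r)/r$. The integral equals
$$\sum_\eta|\langle v_\eta,v'_\eta\rangle|^2\le\max_\eta\|v_\eta\|^2,$$
which proves this case.

*The sign $-$.* Repeat the construction for $\Pi\circ\iota$ and $\sigma_p\circ\iota$, with ψ conjugated. The distinguished vectors are now $w_{n+1}v_0$ and $w_nu_0$. The Whittaker functions are $\widetilde W(g)=W(wg^\iota)$, with $w=w_{n+1}$ or $w_n$. Call the resulting vectors $v_u^\iota\in V$. Since ι exchanges $n^+$ and $n^-$, the argument above proves the estimate with sign $-$ for these vectors. It remains to show that $v_u$ is a multiple of $v_u^\iota$.

For $v\in V$ and $u\in U$, put
$$Z(s)=\int_{N_n\backslash H}W_v(h)W_u(h)|\det h|^s\,dh,$$
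and define $\widetilde Z(s)$ using $\widetilde W_v$ and $\widetilde W_u$. By (F2) and multiplicativity [JPSS], the $L$-factors of $\Pi\times\sigma_p$ and its dual equal 1, and the γ-factor is constant. Hence $Z$ and $\widetilde Z$ are Laurent polynomials in $p^{-s}$, and
$$\widetilde Z(-s)=c\,Z(s),$$
with $c\neq0$ independent of $s$, $u$ and $v$.

By Lemma 3(a), the integrands are supported where $|a_1|\le\dots\le|a_n|\le1$. Only $N_nK_n$ therefore contributes to the constant terms. By Lemma 3(b), the constant term of $Z$ is
$$\int_{K_n}\langle\kappa v,v_0\rangle\langle\kappa u,u_0\rangle\,d\kappa=\langle v,v_u\rangle.$$
Likewise that of $\widetilde Z$ is $\langle v,v_u^\iota\rangle$. As $v$ is arbitrary, $v_u^\iota=\bar c\,v_u$. ∎

For $g\in G$, over any ring, write
$$\mathbf x=\binom xa\ \text{ for the last column of }g,\qquad \mathbf y=(y,b)\ \text{ for the last row of }g^{-1}.\tag{1}$$
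Thus $yx+ab=1$.

**Proposition 5.** *Suppose $p\mid q$ and $g\in K_{n+1}$. Put $\Delta=\min\{(bx,r),(ay,r)\}$. Then*
$$\|PgP\|\ll\begin{cases}\Delta^{1/4}r^{-1/4}&\text{if }k=1,\\ \Delta^{1/4}r^{-1/8}&\text{if }k\ge2.\end{cases}$$

*Proof.* Let $\Gamma=\mathbb Z_p^\times$ if $k=1$, and $\Gamma=1+2p\mathbb Z_p$ otherwise. Give Γ its probability measure. The projection $P_\Gamma=\int_\Gamma\bar\omega(z)d(z)\,dz$ satisfies $P\le P_\Gamma$. Hence
$$\|PgP\|^2=\|PgPg^{-1}P\|\le\|\mathcal B\|,\qquad \mathcal B=PgP_\Gamma g^{-1}P\ge0.$$
Put $g_z=g\,d(z)g^{-1}=1+(z-1)\mathbf{xy}$.

*Step 1: choice of an eigenvector.* Consider the matrices
$$m(c)=\mathrm{diag}(1_n+cxy,\ 1+cyx),\qquad c\in\mathbb Z_p,\quad 1+cyx\in\mathbb Z_p^\times.$$
They commute with each other and preserve $E$. They multiply both $\mathbf x$ and $\mathbf y$ by $1+cyx$, so they commute with every $g_z$, and hence with $\mathcal B$. We may therefore choose a unit vector $v\in E$ in the top eigenspace of $\mathcal B$ that is an eigenvector of every $m(c)$. Then
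$$\|PgP\|^2\le\int_\Gamma|\langle g_zv,v\rangle|\,dz.\tag{2}$$

*Step 2: factorisation.* Write $s=z-1$ and $e=1+sab$. If $e$ is a unit, direct multiplication gives
$$g_z=n^+(sbx/e)\;n^-(saey/z)\;m(s/e)\,d(e^2/z).$$
The last two factors act on $v$ by scalars of modulus one.

Write $s=p^js_0$ with $s_0$ a unit, and put $\zeta=s_0^2/z$. Conjugation by $d(z')$, for a unit $z'$, does not change matrix coefficients at $v$. Taking $z'=z/(s_0e)$ and $z'=s_0/e$ gives
$$|\langle g_zv,v\rangle|=|\langle n^+(\zeta p^jbx)\,n^-(p^jay)v,v\rangle|=|\langle n^+(p^jbx)\,n^-(\zeta p^jay)v,v\rangle|.$$
For fixed $j$, only one factor in each expression depends on ζ. By Lemma 4, one of the two expressions has mean $O\big((p^j\Delta/r)^{1/2}\big)$ when ζ is uniformly distributed in $\mathbb Z_p$.

*Step 3: the case $k=1$.* Discard the at most two classes of $z$ modulo $p$ for which $s$ or $e$ is not a unit. On the remaining classes $j=0$, and $z\mapsto\zeta=(z-1)^2/z$ is at most two-to-one modulo $p$. So (2) is $\ll p^{-1}+(\Delta/p)^{1/2}$, as required.

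*Step 4: the case $k\ge2$.* Now $e$ is always a unit, $2p\mid p^j$ in $\mathbb Z_p$, and the valuation $j$ occurs with probability $O(p^{1-j})$. For fixed $j$ and units $s_0,s_1$,
$$|\zeta(s_0)-\zeta(s_1)|=|s_0-s_1|\,|s_0+s_1+p^js_0s_1|.$$
The two factors on the right have sum $s_0(2+p^js_1)$, of absolute value $|2|$. So one of them has absolute value at least $|2|$. Each is an isometric affine function of $s_0$. The preimage of a ball of radius η therefore lies in two balls of radius $\eta/|2|$, and the distribution of ζ has bounded density. Hence (2) is
$$\ll\sum_{j\ge1}p^{1-j}(p^j\Delta/r)^{1/2}\ll(p\Delta/r)^{1/2}\le\Delta^{1/2}r^{-1/4}.\qquad∎$$

## 5. The cusp form

Let $\tau=\mathrm{diag}(Q^{-n},\dots,Q^{-1})\in H(\mathbb R)$. Write $\delta_G,\delta_H$ for the modular characters of the Borel subgroups. Then $\det\tau=D^{-1}$ and $\delta_G(\tau)=\delta_H(\tau)/D$.

Fix a nonzero $O(n)$-finite function $W'_\infty$ in the $\bar\psi_0$-Whittaker model of $\sigma_\infty$. Let $\varphi\in\sigma$ have $\bar\psi$-Whittaker function
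$$W_\varphi(h)=\delta_H(\tau)^{-1/2}\,W'_\infty(\tau h_\infty)\prod_pW'_p(h_p).$$
Here $W'_p=W_{u_0}$ for $p\mid Q$, while $W'_p$ is spherical for $p\nmid Q$. In all cases $W_p'(1)=1$.

For $h\in H(\mathbb R)$, put
$$\vartheta(h)=\#\{x\in\mathbb Z^n:|h^{-1}x|\le1\}\cdot\#\{y\in\mathbb Z^n:|yh|\le1\}.$$
We view functions on $H(\mathbb Z)\backslash H(\mathbb R)$ as right $H(\hat{\mathbb Z})$-invariant functions on $[H]$.

**Lemma 6.** *The Petersson norm satisfies $\|\varphi\|\preccurlyeq1$. For $2\le X\le q$,*
$$\int_{h\in[H],\ X^{-1}\le|\det h|\le2X}|\varphi(h)|^2\vartheta(h)\,dh\preccurlyeq X.$$

*Proof.* Fix $s=1+\eta$ with $\eta>0$ small, and let
$$\mathcal E(h)=|\det h|^s\sum_{0\ne y\in\mathbb Z^n}|yh|^{-ns}.$$
By Rankin–Selberg unfolding [JS1], the integral of $|\varphi|^2\mathcal E$ modulo the centre is a constant times
$$L^Q(s,\sigma\times\tilde\sigma)\,I_\infty(s)\prod_{p\mid Q}I_p(s).$$
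The archimedean integral converges for $s\geq1$. The substitution $h\mapsto(Q\tau)^{-1}h$ preserves the last row, and gives $I_\infty(s)\ll Q^{sn(n-1)/2}$. For $r=p^k\Vert Q$,
$$I_p(s)=\int_{N_n\backslash H}|W'_p(h)|^2\,1_{\mathbb Z_p^n}\big((0,\dots,0,1)h\big)|\det h|^s\,dh.$$
By Lemma 3(a), $|\det h|\le1$ on the support, so $I_p(s)\le I_p(1)$. The Kirillov norm is $H(\mathbb Q_p)$-invariant [Be]. The Iwasawa decomposition and Lemma 3(c) therefore give
$$I_p(1)=(1-p^{-n})^{-1}\int_{N_{n-1}\backslash\mathrm{GL}_{n-1}}|W'_p|^2\ll r^{-n(n-1)/2}.$$
With (F3), we obtain $\int|\varphi|^2\mathcal E\ll q^{n^2\eta+\varepsilon}$.

The same argument applies to $h\mapsto\varphi(h^\iota)$. At $p\mid Q$ its Whittaker function is the $w_n$-translate of the normalised vector of Lemma 3. At infinity we use $w_n\tau^{-1}w_n=Q^{n+1}\tau$. Thus the same bound holds with $\mathcal E(h^\iota)$ in place of $\mathcal E(h)$.

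Let $\mu_1\le\dots\le\mu_n$ be the successive minima of $\mathbb Z^nh$. By the theorems of Minkowski and Mahler, for $T>0$,
$$\#\{y:|yh|\le T\}\asymp\prod_i(1+T/\mu_i),\qquad\#\{x:|h^{-1}x|\le T\}\asymp\prod_i(1+T\mu_i).\tag{3}$$
If $|\det h|=1$, then $\prod\mu_i\asymp1$, and so
$$\vartheta(h)\asymp\prod_{\mu_i<1}\mu_i^{-2}\asymp\prod_{\mu_i>1}\mu_i^2.$$
One of these products has at most $n/2$ factors. Therefore
$$\vartheta(h)\ll\mu_1^{-n}+\mu_n^n\ll\mathcal E(h)+\mathcal E(h^\iota).$$
For general $h$, rescaling costs a factor $\max(|\det h|,|\det h|^{-1})\le2X$, and the central integration costs $O(\log X)$. Since $\mathcal E\gg1$ and η is arbitrary, both assertions follow. ∎

## 6. The amplified geometric estimate

Put $\alpha=1/8$, or $\alpha=1/4$ if $q$ is squarefree. Define $X$ by
$$X^{n+9/4}=q^\alpha.\tag{4}$$
Fix a smooth decreasing function $\Psi_0$ equal to 1 on $(0,1]$ and to 0 on $[2,\infty)$. Put
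$$\Psi(y)=\Psi_0(y/X)-\Psi_0(yX),\qquad\phi(h)=\varphi(h)|\det h|^{it}\,\Psi(|\det h|).$$

Let $\mathcal L$ be the set of primes in $[X,2X]$ not dividing $Q$, so that $|\mathcal L|\gg X/\log X$. Define a test function on $G(\mathbb A)$ by
$$f=f_\infty\otimes\bigotimes_{p\mid Q}f_p\otimes\sum_{\ell\in\mathcal L}T_\ell,$$
with the following components.

- $T_\ell$ is $\ell^{-n/2}$ times the indicator of the double coset of $\mathrm{diag}(\ell,1,\dots,1)$, in the spherical Hecke algebra away from $Q$.
- For $p\mid Q$, we set $f_p(g)=\dim V\cdot\langle v_0,gv_0\rangle$ on $K_{n+1}$, and $f_p=0$ elsewhere. This is a self-adjoint idempotent that fixes $v_0$.
- $f_\infty$ is smooth, satisfies $\|f_\infty\|_\infty\preccurlyeq1$, and is supported in a fixed compact neighbourhood Ω of 1. It will be chosen in §7. We take Ω so small that every $g\in\Omega\Omega^{-1}$ has, in the notation (1),
$$|x|,|y|\le1,\qquad \tfrac12\le a,b\le2.\tag{5}$$

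Define
$$\Theta(g)=\int_{[H]}\phi(h)\sum_{\gamma\in G(\mathbb Q)}f(h^{-1}\gamma g)\,dh.$$
Since φ is cuspidal and $f$ has compact support, Θ is rapidly decreasing on $[G]$. It has compact support in $|\det g|$.

**Proposition 7.** $\|\Theta\|^2_{L^2([G])}\preccurlyeq X$.

*Proof.* Let $F=f*f^*$, where $f^*(g)=\overline{f(g^{-1})}$. Unfolding gives
$$\|\Theta\|^2=\iint_{[H]^2}\phi(h_1)\overline{\phi(h_2)}\sum_{\gamma\in G(\mathbb Q)}F(h_1^{-1}\gamma h_2)\,dh_1dh_2.$$
We split the sum according to whether γ lies in $M=H\times\mathrm{GL}_1$. At each $p\mid Q$, Lemma 3(d) gives
$$\dim V\cdot\operatorname{vol}(J_n)\ll1.\tag{6}$$

*Step 1: the terms with $\gamma\in M(\mathbb Q)$.* These contribute
$$\sum_{a\in\mathbb Q^\times}\int_{H(\mathbb A)}F(\mathrm{diag}(h,a))\,\langle\varphi,h\varphi\rangle\,c(|\det h|)\,dh,$$
where $c\ll\log X$ comes from the central integral. The matrix coefficient is $\|\varphi\|^2$ times a product of local coefficients, each bounded by 1.

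Consider the term $T_{\ell_1}*T_{\ell_2}^*$ of $F$. Only $O(1)$ values of $a$ occur, and the archimedean integral is $\preccurlyeq1$. At $p\mid Q$, Lemma 3(c) restricts $h_p$ to $aJ_n$, so the local integral is $O(1)$ by (6).

At $\ell\in\mathcal L$ we integrate the spherical coefficient over double cosets of $H(\mathbb Z_\ell)$, on each of which $|\det|$ is constant. For the types $(1,0,\dots,0)$ and $(0,\dots,0,-1)$, the integral has modulus $\ell^{(n-1)/2}|\lambda(\ell)|$. For the type $(1,0,\dots,0,-1)$, it is $O(\ell^{n-1}(1+|\lambda(\ell)|^2))$.

If $\ell_1\ne\ell_2$, each prime $\ell=\ell_i$ therefore contributes $O(\ell^{-1/2}(1+|\lambda(\ell)|))$.

If $\ell_1=\ell_2=\ell$, then $T_\ell*T_\ell^*$ is $\ell^{-n}$ times the double coset of type $(1,0,\dots,0,-1)$, plus $O(1)$ times the unit element. Its contribution is $O(1+|\lambda(\ell)|^2)$.

By Cauchy–Schwarz, (F3) and Lemma 6, the total is
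$$\preccurlyeq\sum_{\ell\in\mathcal L}(1+|\lambda(\ell)|^2)\preccurlyeq X.$$

*Step 2: averaging the remaining terms.* Let $K_Q=\prod_{p\mid Q}H(\mathbb Z_p)$. In this step $V,U,E,v_0,u_0,J_n$ denote products of the local objects over $p\mid Q$. Put
$$\mathbf a(h)=\int_{K_Q}\phi(h\kappa)\,\kappa v_0\,d\kappa,\qquad \mathbf m(h)^2=\int_{K_Q}|\phi(h\kappa)|^2\,d\kappa.$$
For fixed $h$, the function $\kappa\mapsto\phi(h\kappa)$ equals $\langle\kappa u_0,u\rangle$ for some $u\in U$. Hence $\mathbf a(h)\in E$. Lemma 3(c) gives $\|\mathbf a(h)\|^2=\operatorname{vol}(J_n)\,\mathbf m(h)^2$.

For $g\in\prod_{p\mid Q}G(\mathbb Z_p)$,
$$\iint_{K_Q^2}\phi(h_1\kappa_1)\overline{\phi(h_2\kappa_2)}\prod_{p\mid Q}f_p(\kappa_1^{-1}g\kappa_2)\,d\kappa_1d\kappa_2=\dim V\cdot\langle\mathbf a(h_1),g\,\mathbf a(h_2)\rangle.$$
By (6), this is $\preccurlyeq\beta(g)\,\mathbf m(h_1)\mathbf m(h_2)$, where
$$\beta(g)=\prod_{p\mid Q}\|Pg_pP\|.$$
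Extend β by zero, and define
$$F^+=|f_\infty*f_\infty^*|\otimes\beta\otimes\sum_{\ell_1,\ell_2}T_{\ell_1}*T_{\ell_2}^*.$$
This function is bi-$H(\hat{\mathbb Z})$-invariant and invariant under inversion. Using $2\mathbf m(h_1)\mathbf m(h_2)\le\mathbf m(h_1)^2+\mathbf m(h_2)^2$, we find that the terms with $\gamma\notin M(\mathbb Q)$ contribute
$$\preccurlyeq\int_{[H]}|\phi(h)|^2\mathcal N(h)\,dh,\qquad\mathcal N(h)=\sum_{\substack{\gamma\in G(\mathbb Q)/H(\mathbb Q)\\ \gamma\notin M(\mathbb Q)}}\int_{H(\mathbb A)}F^+(h^{-1}\gamma h')\,dh'.$$
By Lemma 6, it suffices to prove that $\mathcal N(h)\preccurlyeq\vartheta(h)$ for $h\in H(\mathbb R)$.

*Step 3: counting.* Fix $\ell_1,\ell_2$. The coset $\gamma H(\mathbb Q)$ is determined by the pair $(\mathbf x,\mathbf y)$ attached to γ in (1). The condition $\gamma\notin M$ means $(x,y)\neq(0,0)$. The pair attached to $h^{-1}\gamma h'$ is $(h^{-1}\mathbf x,\mathbf yh)$.

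The archimedean integral is $\preccurlyeq1$. By (5), it vanishes unless
$$|h^{-1}x|\le1,\qquad|yh|\le1,\qquad\tfrac12\le a,b\le2.\tag{7}$$

At the finite places, the coset $h'H(\hat{\mathbb Z})$ is determined by the lattice $\Lambda_2=\mathbb Q^{n+1}\cap\gamma h'\hat{\mathbb Z}^{n+1}$. This lattice satisfies $\mathbf x\in\Lambda_2$ and $\mathbf y\Lambda_2\subset\mathbb Z$. Apart from the weight β, the finite integral is thus at most $X^{-n}$ times the number of chains
$$\mathbb Z^{n+1}\supset\Lambda_1\subset\Lambda_2$$
with respective indices $\ell_1,\ell_2$ and with these two properties. In particular $\ell_2\mathbf x$ and $\ell_1\mathbf y$ are integral.

There are $O(X^n)$ choices for $\Lambda_1$. If $y$ is not integral there is at most one, namely $\{z\in\mathbb Z^{n+1}:\mathbf yz\in\mathbb Z\}$. Given $\Lambda_1$, there are $O(X^n)$ choices for $\Lambda_2$. If $x$ is not integral there is at most one, namely $\Lambda_1+\mathbb Z\mathbf x$. So the number of chains is
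$$\ll(1+X^n1_{x\in\mathbb Z^n})(1+X^n1_{y\in\mathbb Z^n}).\tag{8}$$

By (7), $\ell_2a$ and $\ell_1b$ are *positive* integers of size $O(X)$. Their product is $\ell_1\ell_2(1-yx)$. So there are $O(X^\varepsilon)$ pairs $(a,b)$ for each $(x,y)$.

Apply Proposition 5 at $p\mid q$, and the trivial bound $\|Pg_pP\|\le1$ at $p\mid q_0$. If $x\ne0$, then $(b,q)\ll X$ gives
$$\beta\preccurlyeq q^{-\alpha}X^{1/4}(x,q).$$
If $x=0$, then $y\ne0$, and we use the same bound with $(y,q)$.

These gcds are harmless on average. Suppose that an ellipsoid centred at 0 contains $S$ points of a lattice. Counting along rays shows that at most $S/d$ of its nonzero points are divisible by $d$. So the sum of $(x,q)$ over its nonzero points is at most $S\sum_{d\mid q}1$.

Now sum (8), with these gcd weights, over $x\in\ell_2^{-1}\mathbb Z^n$ and $y\in\ell_1^{-1}\mathbb Z^n$ satisfying (7). By (3) the result is $\preccurlyeq X^{2n}\vartheta(h)$. There are $O(X^2)$ pairs $(\ell_1,\ell_2)$, so by (4),
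$$\mathcal N(h)\preccurlyeq X^2\cdot X^{-n}\cdot q^{-\alpha}X^{1/4}\cdot X^{2n}\vartheta(h)=\vartheta(h).\qquad∎$$

## 7. The spectral side

### 7.1. The archimedean vector

For $\nu\in\mathbb C^{n+1}$, let $I_\nu$ be the normalised induction of $\bigotimes_j|\cdot|^{\nu_j}$ to $G(\mathbb R)$. We realise it on a fixed Fréchet space $\mathcal V$ of smooth functions on $O(n+1)$. Let $W_{v,\nu}$ be the Jacquet Whittaker function of $v\in\mathcal V$ for $\psi_0$, and put
$$Z(s,\nu,v)=\int_{N_n(\mathbb R)\backslash H(\mathbb R)}W_{v,\nu}(h)W'_\infty(h)|\det h|^s\,dh.$$

We use the following results from [J1, Theorem 2.1 and §§3, 5].

- There is $B\geq2$ such that $Z$ and its dual integral converge absolutely, and are holomorphic in ν, for $\Re s\ge B$ and $|\nu|\le1$. On $\Re s=B$ they are uniformly bounded by a continuous seminorm of $v$.
- For each ν, the function $Z$ is an entire multiple of $\prod_jL(\frac12+s+\nu_j,\sigma_\infty)$. It is bounded at infinity in vertical strips and satisfies the local functional equation.

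**Lemma 8.** *(a) There are a polynomial $R$ with no zeros in $\Re s\ge0$, and a continuous seminorm $\mathcal S$ on $\mathcal V$, such that*
$$Z(s,\nu,v)\prod_jR(s+\nu_j)\ll(1+|s|)^A\mathcal S(v)\qquad(|\Re s|\le1,\ |\nu|\le1).$$
*The left side is holomorphic in $(s,\nu)$.*

*(b) There are $A_1=A_1(n,\sigma_\infty)\ge1$, an $O(n+1)$-finite vector $v_\infty$, and a function $f_\infty$ as in §6, such that $v_\nu=I_\nu(f_\infty)v_\infty$ satisfies*
$$\|v_\infty\|+\mathcal S(v_\nu)\preccurlyeq1,\qquad|Z(it,\nu,v_\nu)|\ge\tfrac12\qquad(|\nu|\le\mathcal T^{-A_1}).$$

*Proof.* (a) Let the zeros of $R$ be the poles of $L(\frac12+s,\sigma_\infty)$ in $\Re s\ge-B-2$, with multiplicity. They have negative real part by (F1). The product is then holomorphic in $s$ for $|\Re s|\le B$.

It satisfies the stated bound, and is holomorphic in ν, on the line $\Re s=B$. The same holds on $\Re s=-B$, by the functional equation and Stirling's formula. Cauchy's formula on these two lines, with kernel $e^{(z-s)^2}/(z-s)$, gives the claim.

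(b) The representation $I_0$ is irreducible, unitary and generic. Restriction of its Whittaker model to $H(\mathbb R)$ is injective, and the image contains $C_c^\infty(N_n\backslash H,\psi_0)$ [JS1, J2, Ke].

Fix ξ in this last space with $\int\xi W'_\infty=1$. Let $v\in\mathcal V$ correspond to $\xi|\det|^{-it}$, so that $Z(it,0,v)=1$. By the closed graph theorem, applied to functions with fixed support, each continuous seminorm of $v$ is $\mathcal T^{O(1)}$. Take for $v_\infty$ a sufficiently close $O(n+1)$-finite approximation to $v$.

Let $f_\infty\ge0$ have integral 1, support in the η-neighbourhood of 1, and size $O(\eta^{-(n+1)^2})$. Then $\mathcal S(v_\nu-v_\infty)\ll\eta\mathcal T^{O(1)}$, uniformly for $|\nu|\le1$. For small ν, part (a) and Cauchy's estimate give
$$Z(it,\nu,v_\nu)-Z(it,0,v_\infty)\ll(\eta+|\nu|)\mathcal T^{O(1)}.$$
Choose $\eta=\mathcal T^{-A_1}$ with $A_1$ large. ∎

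### 7.2. The Eisenstein period

For $p\mid Q$, take the section of the principal series that is supported on the Borel subgroup times $w_{n+1}J_{n+1}$, and equals $\psi(j)$ at $w_{n+1}j$. Its restriction to $K_{n+1}$ is independent of ν, has norm at most 1, and is a multiple of $v_0$. Its Jacquet integral at the identity is $\operatorname{vol}N_{n+1}(\mathbb Z_p)=1$.

Use $v_\infty$ at infinity and the spherical section at the other primes. Let $\mathrm{Eis}_\nu$ be the resulting Borel Eisenstein series on $G$. For $\nu\in i\mathbb R^{n+1}$, put
$$\Phi_\nu(g)=\int_{G(\mathbb A)}f(g')\,\mathrm{Eis}_\nu(gg')\,dg',\qquad\mathcal P(\nu)=\int_{[G]}\Theta\cdot\mathrm{Eis}_\nu=\int_{[H]}\phi\,\Phi_\nu.$$
Bessel's inequality for the Langlands spectral decomposition [MW, Chapter VI], together with Proposition 7, gives
$$\int_{i\mathbb R^{n+1}}|\mathcal P(\nu)|^2\,|d\nu|\ll\|v_\infty\|^2\|\Theta\|^2\preccurlyeq X.\tag{9}$$

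The amplifier acts by $\mathcal A(\nu)=\sum_{\ell\in\mathcal L}\sum_j\ell^{-\nu_j}$. Apply the Casselman–Shalika formula, and conjugate by τ in the archimedean Jacquet integral. This shows that the ψ-Whittaker function of $\Phi_\nu$ is
$$W_{\Phi_\nu}(g)=\mathcal A(\nu)\,c(\nu)\,\delta_G(\tau)^{-1/2}\,W_{v_\nu,\nu}(\tau g_\infty)\prod_pW_{p,\nu}(g_p),$$
where
$$W_{p,\nu}(1)=1,\qquad |c(\nu)|=\prod_{i<j}|\zeta^Q(1+\nu_i-\nu_j)|^{-1}.$$

We claim that
$$\mathcal P(\nu)=\int_{N_n(\mathbb A)\backslash H(\mathbb A)}W_{\Phi_\nu}(h)W_\varphi(h)|\det h|^{it}\,\Psi(|\det h|)\,dh.\tag{10}$$
Expand $\Phi_\nu$ in a Fourier series along $n^+$. Its constant term is orthogonal to φ on each fibre of $|\det|$, because $\Phi_\nu$ has cuspidal support on the Borel subgroup and $n\geq2$.

The nonzero frequencies form one $H(\mathbb Q)$-orbit, whose stabiliser is the mirabolic subgroup. Unfold this orbit, insert the Whittaker expansion of φ, and integrate over $N_n(\mathbb Q)\backslash N_n(\mathbb A)$. This gives (10).

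To justify these steps, use Iwasawa coordinates $y_i=a_i/a_{i+1}$, with $a_{n+1}=1$. The integrand is bounded by a fixed power of $\prod_i\max(|y_i|,|y_i|^{-1})$ times a Schwartz–Bruhat function of $y$. The decay in $y_1,\dots,y_{n-1}$ comes from $W_\varphi$, and the decay in $y_n$ from the nonzero Fourier coefficient of $\Phi_\nu$. On the support of Ψ we may insert any large power of $|\det h|=\prod|y_i|^i$. This gives absolute convergence.

By Mellin inversion,
$$\Psi(y)=\frac1{2\pi i}\int_{(B')}\mathcal G(s)(X^s-X^{-s})y^s\,ds,$$
where $B'$ is large. The function $\mathcal G$ depends only on $\Psi_0$ and decays rapidly in vertical strips. Its only pole is simple, at $0$, with residue 1.

Insert this in (10) and factor the integral. The local factors are as follows.

- At $p\nmid Q$ we obtain $\prod_jL(\frac12+it+s+\nu_j,\sigma_p)$.
- At $p\mid Q$ we obtain $\operatorname{vol}(J_n)$, by Lemma 3(c). The product of these volumes is at least $D^{-1}$.
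- At infinity we obtain
$$\delta_G(\tau)^{-1/2}\delta_H(\tau)^{1/2}D^{s+it}Z(s+it,\nu,v_\nu)=D^{1/2+s+it}Z(s+it,\nu,v_\nu).$$

Consequently
$$|\mathcal P(\nu)|\gg|\mathcal A(\nu)c(\nu)|\,D^{-1/2}\left|\frac1{2\pi i}\int_{(B')}\mathcal G(s)(X^s-X^{-s})\mathcal Z_\nu(s)\,ds\right|,$$
where
$$\mathcal Z_\nu(s)=D^s\,Z(s+it,\nu,v_\nu)\prod_{j=1}^{n+1}L^Q(\tfrac12+it+s+\nu_j,\sigma).$$

The function $\mathcal Z_\nu$ is entire, because the completed $L$-function of σ is entire. It has polynomial growth in vertical strips. Choose $b_0\in[\frac12-\varepsilon,\frac12]$ so that $R$ has no zero on $\Re s=-b_0$. Lemma 8 and the convexity bound give
$$\mathcal Z_\nu(s)\preccurlyeq D^{1/2}(1+|s|)^A\qquad(\Re s=\pm b_0).$$
Move the term with $X^{-s}$ to $\Re s=b_0$, and the term with $X^s$ to $\Re s=-b_0$. The only residue is $\mathcal Z_\nu(0)$, and the shifted integrals are $\preccurlyeq D^{1/2}X^{-1/2}$. Therefore
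$$|\mathcal Z_\nu(0)|^2\preccurlyeq\frac{D\,|\mathcal P(\nu)|^2}{|\mathcal A(\nu)c(\nu)|^2}+\frac DX\qquad(\nu\in i\mathbb R^{n+1},\ |\nu|\le\mathcal T^{-A_1}).\tag{11}$$

## 8. Proof of Theorem 2

Put $\varrho=q^{-\varepsilon}\mathcal T^{-A_1}$ and $\mathcal F(u)=L^Q(\frac12+it+iu,\sigma)$. Restrict ν to the box
$$\nu_j\in i\,\mathcal I_j,\qquad\mathcal I_j=[2j\varrho,(2j+1)\varrho]\qquad(1\le j\le n+1).$$
For large $q$, three estimates hold on this box.

- $|\mathcal A(\nu)|\gg X/\log X$, because $|\nu_j|\log 2X\le1$.
- $|c(\nu)|^{-1}\preccurlyeq1$, because $\varrho\le|\nu_i-\nu_j|\le1$ for $i\neq j$.
- $|Z(it,\nu,v_\nu)|\ge\frac12$, by Lemma 8.

Integrating (11) over the box and using (9), we obtain
$$\prod_{j=1}^{n+1}\int_{\mathcal I_j}|\mathcal F(u)|^2\,du\preccurlyeq\frac DX.\tag{12}$$

It remains to pass to the value at $u=0$. By convexity and Cauchy's estimates, on $|u|\le(2n+3)\varrho$ the function $\mathcal F$ differs from its Taylor polynomial of degree $m$ at 0 by $O_m((q\mathcal T)^n\varrho^{m+1})$. This is $O(1)$ once $m$ is large in terms of $n$ and ε. All norms on the polynomials of degree at most $m$ are equivalent. Rescaling by $\varrho$ therefore gives
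$$|\mathcal F(0)|^2\ll1+\varrho^{-1}\int_{\mathcal I_j}|\mathcal F(u)|^2\,du\qquad\text{for every }j.$$
So either $\mathcal F(0)\ll1$, or (12) yields $|\mathcal F(0)|^{2(n+1)}\preccurlyeq D/X$. In both cases
$$L^Q(\tfrac12+it,\sigma)\preccurlyeq q^{n/4}X^{-1/(2(n+1))}.$$
By (4), the exponent saved is
$$\frac{2\alpha}{(n+1)(4n+9)}.$$
This equals $\delta_n$ for $\alpha=1/8$, and $2\delta_n$ for $\alpha=1/4$. Theorem 2 follows, and with it Theorem 1. ∎
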